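\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\TT}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\bA}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\eps}{\epsilon}
\newcommand{\Tbar}{\overline T}
\newcommand{\Rbar}{\overline R}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\fib}{fib}
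\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Lifting Mod $p$ Representations and Cohomological Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\geq5$ be a prime. We prove that a profinite group has $p$-cohomological dimension at most two if all of its mod $p$ representations lift to Witt vectors. For absolute Galois groups we need only lifts modulo $p^2$, and we treat every prime: the lifting question of Khare and Serre has a negative answer over every field of virtual $p$-cohomological dimension at least three (at least four if $p=2$). These bounds are sharp. The main step is to express every degree three cohomology class of a torsion-free $p$-adic analytic pro-$p$ group as a characteristic class of a representation over the dual numbers.
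\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime and $G$ a profinite group. Following \cite{KL,KM}, call $G$ \emph{$p$-liftable} if every continuous homomorphism $G\to\GL_n(\FF_p)$ lifts to $\GL_n(\ZZ/p^2)$. Call it \emph{Witt-liftable at $p$} if each such homomorphism lifts to $\GL_n(W(\FF))$ for some finite extension $\FF/\FF_p$. The second property implies the first. The problem of deciding which groups have these properties comes from Galois deformation theory, and from the question of Khare and Serre whether all absolute Galois groups are $p$-liftable. Khare and Larsen \cite{KL} took it up for other groups.

There are many positive results. Two-dimensional Galois representations lift modulo $p^2$ over any field \cite{Kha}. Surface groups are $p$-liftable \cite{CDF}. Galois groups of local fields are $p$-liftable \cite{Boc} and even Witt-liftable; see \cite[\S2.4.4]{CHT} for residue characteristic different from $p$ and \cite{Luo} in general. In the other direction, Merkurjev and Scavia answered the question of Khare and Serre negatively using generic Galois extensions \cite{MS1,MS2}. Global fields are studied in \cite{Sca}. De Clercq \cite{DeC} showed that $\ZZ_2^4$ and $\ZZ_3^3$ are not liftable, and likewise $\ZZ_p^3$ for primes $p\geq 5$ satisfying an arithmetic condition.

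These counterexamples concern particular groups. Our main result is a restriction that applies to all profinite groups, with no finiteness hypothesis.

\begin{thm}\label{thm:main}
Let $p\geq5$. If a profinite group $G$ is Witt-liftable at $p$, then $\cd_pG\leq2$.
\end{thm}

The bound is attained by $\ZZ_p^2$. The theorem is false for $p=2$ and $p=3$, when the cyclic group of order $p$ is Witt-liftable. For Galois groups and for analytic groups we can treat all primes and the weaker lifting property. Put $\delta_p=2$ for odd $p$, and $\delta_2=3$.

\begin{thm}\label{thm:fields}
Let $p$ be any prime and $K$ any field. If the absolute Galois group of $K$ is $p$-liftable, then $\cd_pK(\sqrt{-1})\leq\delta_p$.
\end{thm}

\begin{thm}\label{thm:analytic}
Let $p$ be any prime. A torsion-free $p$-adic analytic pro-$p$ group is $p$-liftable if and only if its dimension is at most $\delta_p$.
\end{thm}

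By Theorem~\ref{thm:analytic}, the bound in Theorem~\ref{thm:fields} is attained by $\mathbf C((x_1))\cdots((x_{\delta_p}))$. The case of $\ZZ_2^3$ was left open in \cite{DeC}. We make no claim about the converses of Theorems~\ref{thm:main} and \ref{thm:fields}, and we do not know whether $p$-liftability suffices in Theorem~\ref{thm:main}.

We now outline the proof. Since $p$-liftability passes to closed subgroups, one might try to find one of the known counterexamples inside any group of large cohomological dimension. Neither finite nor abelian subgroups suffice for this.

\begin{example}
Let $p$ be odd and $\ell\neq p$. A Sylow $p$-subgroup of the Galois group of $\QQ_\ell((t))$ is $\ZZ_p^2\rtimes\ZZ_p$, with a faithful scalar action. It has cohomological dimension three. It has no torsion, and all of its closed abelian subgroups have rank at most two, so they are liftable.
\end{example}

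Instead we build representations out of cohomology classes. To a representation $V$ of $G$ over $\FF_p[\eps]$, where $\eps^2=0$, we attach a class $\theta(V)\in H^3(G,\FF_p)$. Then we argue as follows.
\begin{itemize}
\item If $V/\eps V$ lifts modulo $p^2$, then $\theta(V)=0$.
\item If $p\geq 5$ and $H$ is a torsion-free analytic pro-$p$ group, then \emph{every} class in $H^3(H,\FF_p)$ has the form $\theta(V)$.
\item If $p\geq 5$ and $G$ is Witt-liftable, then every cohomology class of a Sylow $p$-subgroup of $G$ is pulled back from such an $H$, namely the image of a suitable lift.
\end{itemize}
The second step is the main one. It asks for classes in the $K$-theory of $A[\eps]$, where $A$ is the cochain algebra of $H$. As $A$ is not connective, the usual comparison of relative $K$-theory with topological cyclic homology does not apply to it. We prove that comparison using a noncommutative blow-up of the Iwasawa algebra of $H$. We then construct the required classes in topological cyclic homology by localizing near the identity conjugacy class of $H$.

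\subsection{Structure of the Paper}
Section~\ref{sec:obs} recalls the obstruction to lifting and defines $\theta$. Section~\ref{sec:K} proves the comparison theorem, and Section~\ref{sec:TC} uses it to realize cohomology classes. Section~\ref{sec:analytic} treats analytic groups at every prime, and Section~\ref{sec:general} treats Galois groups and arbitrary profinite groups.

\subsection{Notation and Assumptions}
We write $k=\FF_p$. Representations are continuous and are on finite free modules. Cohomology of profinite groups is continuous. We write $\bS$ for the sphere spectrum, $\TT$ for the circle group, and $E^X$ for the spectrum of maps from a space $X$ to a spectrum $E$. Tensor products and limits are derived, and $K$ denotes nonconnective $K$-theory. For cyclotomic spectra we follow \cite{NS}.

We use the following results of Lazard and Serre \cite{Laz,Ser,DDMS}.

\begin{fact}\label{fact:lazard}
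Let $H$ be a torsion-free $p$-adic analytic pro-$p$ group of dimension $d$.
\begin{enumerate}
\item $H$ is a Poincar\'e duality group of dimension $d$. The ring $\Lambda=k[[H]]$ is Noetherian and local of global dimension $d$, and $\operatorname{Ext}^*_\Lambda(k,k)=H^*(H,k)$.
\item For each $m\geq1$, there is an open normal uniform subgroup $U$ such that $U/U^{p^m}\simeq(\ZZ/p^m)^d$ and $H^*(U,k)$ is the exterior algebra on $H^1(U,k)$. The graded ring of $k[[U]]$ for the powers of its augmentation ideal is a polynomial ring on $d$ generators of degree one.
\end{enumerate}
\end{fact}

\section{Obstructions to Lifting}\label{sec:obs}

\subsection{Liftable Groups}
A representation $V$ of $G$ over $k$ has an obstruction class $\xi_V\in H^2(G,\End V)$, which vanishes exactly when $V$ lifts to $\ZZ/p^2$. This class is compatible with extension of $k$, so Witt-liftable groups are $p$-liftable. It can be tested on a Sylow $p$-subgroup. The class of a direct sum is block diagonal, so a direct summand of a liftable representation is liftable. The next lemma is standard; compare \cite[\S2]{KL}.

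\begin{lem}\label{lem:basic}
Closed subgroups of a $p$-liftable group are $p$-liftable. If $p\geq5$, the two-dimensional Jordan block $J_2$ of a cyclic group of order $p$ does not lift modulo $p^2$.
\end{lem}

\begin{proof}
A representation $V$ of a closed subgroup extends to an open subgroup $G'$. It is then a direct summand of the restriction of $\Ind_{G'}^GV$. For the second claim, write a lift of the generator as $1+Y$. Then $Y^2\equiv0\pmod p$, so $Y^4=0$ and $(1+Y)^p=1+pY\neq1$.
\end{proof}

\subsection{A Characteristic Class in Degree Three}
Let $B$ be a ring spectrum and $M$ a bimodule. The $\TT$-spectrum $\THH(B\oplus M)$ of the split square-zero extension is graded by weight in $M$. Its weight one part is $\TT_+\otimes\THH(B;M)$. The trace therefore gives a natural map
\[
\tau:K(B\oplus M)\to\THH(B\oplus M)^{h\TT}\to\bigl(\TT_+\otimes\THH(B;M)\bigr)^{h\TT}=\Sigma\THH(B;M).
\]
This is the map underlying the Dundas--McCarthy theorem on stable $K$-theory \cite{DGM}. By B\"okstedt's theorem, $\pi_*\THH(k)=k[u]$ with $u$ in degree two. Fix the $k$-linear map $\lambda:\THH(k)\to\Sigma^2k$ sending $u$ to $1$.

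\begin{defn}
The composite
\[
B\GL_n(k[\eps])\to\Omega^\infty K(k[\eps])\xrightarrow{\lambda\tau}\Omega^\infty\Sigma^3k
\]
is a class in $H^3(\GL_n(k[\eps]),k)$. For a representation $V$ of $G$ over $k[\eps]$, let $\theta(V)\in H^3(G,k)$ be its pullback.
\end{defn}

The class $\theta(V)$ is natural in $G$ and additive in direct sums.

\begin{lem}\label{lem:theta}
If $V/\eps V$ lifts to $\ZZ/p^2$, then $\theta(V)=0$.
\end{lem}

\begin{proof}
The lift and $V$ together define a representation over $\ZZ/p^2\times_kk[\eps]=\ZZ/p^2\oplus k\eps$. By naturality of $\tau$, it suffices to show that the $k$-linear composite
\[
\THH(\ZZ/p^2;k)\to\THH(k)\xrightarrow{\lambda}\Sigma^2k
\]
is null. This can be checked on $\pi_2$. In degrees at most two, $\THH$ agrees with derived Hochschild homology over $\ZZ$. Hence $\THH_2(\ZZ/I;k)=(I/I^2)\otimes k$, naturally in the ideal $I=(p^a)$. The inclusion $(p^2)\subset(p)$ induces zero on these groups.
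\end{proof}

\section{$K$-Theory of Cochains on an Analytic Group}\label{sec:K}

In this section and the next, $p\geq5$ and $H$ is a torsion-free analytic pro-$p$ group of dimension $d\geq3$. The letter $Q$ runs over the finite quotients of $H$. The cochain algebra of $H$ is the $E_\infty$-$k$-algebra
\[
A=\colim_Qk^{BQ}.
\]
Let $\cC\subset D(\Lambda)$ consist of the complexes with finite-dimensional total cohomology. It is the thick subcategory generated by $k$, so $\cC\simeq\Perf(A)$ by Fact~\ref{fact:lazard}.

Put $K^{\inf}=\fib(K\to\TC)$. For a small $k$-linear stable $\infty$-category $\mathcal E$, put
\[
\cN(\mathcal E)=\fib\bigl(K^{\inf}(\mathcal E\otimes_k\Perf(k[\eps]))\to K^{\inf}(\mathcal E)\bigr).
\]
We will show that $\cN(\cC)=0$. A superscript $c$ denotes compact objects.

\begin{fact}\label{fact:N}
\begin{enumerate}
\item If $B$ is an ordinary associative $k$-algebra, then $\cN(\Perf B)=0$ \cite{McC}.
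\item Let $\cD$ be compactly generated and $k$-linear, and let $\cD'$ be a localizing subcategory generated by compact objects of $\cD$. Then $\cD/\cD'$ is compactly generated by the image of $\cD^c$, and $\cN(\cD'^c)\to\cN(\cD^c)\to\cN((\cD/\cD')^c)$ is a fiber sequence \cite{Nee,BGT}.
\end{enumerate}
\end{fact}

\subsection{Localizing the Rees Ring}
We use algebraic microlocalization, as in \cite{AVV}. Choose $U$ as in Fact~\ref{fact:lazard}. Put $\Delta=H/U$ and $\fa=\ker(\Lambda\to k[\Delta])$. Form the graded ring
\[
R=\bigoplus_{j\in\ZZ}\fa^jt^{-j},\qquad \fa^j=\Lambda\text{ for }j\leq0,
\]
where $t$ is central of degree $-1$. Then $R_0=\Lambda$, the element $t$ is a nonzerodivisor, and $R$ is $t$-adically complete in each degree. The quotient $\Rbar=R/t$ is the skew group ring $P\rtimes\Delta$, where $P$ is the polynomial ring of Fact~\ref{fact:lazard}.

Choose a homogeneous system of parameters $f_1,\dots,f_d$ for $P$ inside $P^\Delta$. These elements are central in $\Rbar$. Choose homogeneous lifts $\tilde f_i\in R$. The commutator with $\tilde f_i$ maps $R$ into $tR$, and in characteristic $p$ its $p^n$-th iterate is the commutator with $\tilde f_i^{\,p^n}$. Thus $\tilde f_i^{\,p^n}$ is central in $R/t^n$. For $I\subset[d]=\{1,\dots,d\}$, define
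\[
R_I=\varprojlim_n\,(R/t^n)[\tilde f_i^{\,-p^n}:i\in I],
\]
with the limit taken in each degree. Then $R_\emptyset=R$, the element $t$ is a nonzerodivisor in $R_I$, and $R_I/t=\Rbar[1/f_I]$ with $f_I=\prod_{i\in I}f_i$.

Let $\cD_I$ be the full subcategory of the derived category of graded $R_I$-modules on the objects $M$ with $M[1/t]=0$. Write $M/t$ for the cone of $t$. The functor $M\mapsto M/t$ is conservative on $\cD_I$, so the grading shifts of $R_I/t$ are compact generators. For $M\in\cD_\emptyset$, put $M_I=R_I\otimes_RM$. Then
\begin{equation}\label{eq:modt}
M_I/t=(M/t)[1/f_I].
\end{equation}
Checking the unit and counit modulo $t$, we see that restriction identifies $\cD_I$ with the full subcategory of $\cD_\emptyset$ on which $f_I$ acts invertibly modulo $t$. The corresponding localization functor is $M\mapsto M_I$.

For $J\subset[d]$ disjoint from $I$, let $\cD_{I,J}\subset\cD_I$ consist of the $M$ with $(M/t)[1/f_j]=0$ for all $j\in J$. It is generated by the grading shifts of the Koszul complex of $(f_j)_{j\in J}$ on $R_I/t$, which are compact. Define
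\[
\cX=(\cD_\emptyset/\cD_{\emptyset,[d]})^c.
\]
When $\Lambda$ is commutative, $\cX$ consists of the perfect complexes on the blow-up of $\fa$ which are supported on the exceptional divisor.

\begin{lem}\label{lem:X}
We have $\cN(\cX)=0$.
\end{lem}

\begin{proof}
Suppose $I\neq\emptyset$. Then $R_I$ and $R_I[1/t]$ contain a homogeneous unit of positive degree. Their categories of graded modules therefore have compact projective generators, so they are module categories of ordinary $k$-algebras. Applying Fact~\ref{fact:N} to the localization $R_I\to R_I[1/t]$ gives $\cN(\cD_I^c)=0$.

For any disjoint $I,J$ and $j\notin I\cup J$, we have $\cD_{I,J}/\cD_{I,J\cup\{j\}}\simeq\cD_{I\cup\{j\},J}$. This gives a fiber sequence
\[
\cN(\cD^c_{I,J\cup\{j\}})\to\cN(\cD^c_{I,J})\to\cN(\cD^c_{I\cup\{j\},J}).
\]
Induction on $|J|$ shows that $\cN(\cD_{I,J}^c)=0$ whenever $I\neq\emptyset$. The sequences with $I=\emptyset$ then show that $\cN(\cD^c_{\emptyset,[d]})\to\cN(\cD^c_\emptyset)$ is an equivalence. Its cofiber is $\cN(\cX)$.
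\end{proof}

\subsection{Comparison with Topological Cyclic Homology}

\begin{lem}\label{lem:retract}
The category $\cC$ is a $k$-linear retract of $\cX$.
\end{lem}

\begin{proof}
For $M\in\cD_\emptyset$, form the \v Cech complex $\check M=\lim_{I\neq\emptyset}M_I$. By \eqref{eq:modt}, the fiber of $M\to\check M$ lies in $\cD_{\emptyset,[d]}$. Also $\check M$ is right orthogonal to that subcategory. So mapping spectra in the quotient are
\begin{equation}\label{eq:maps}
\Map(M,\check M')=\lim_{I\neq\emptyset}\Map_{\cD_I}(M_I,M'_I).
\end{equation}
Define $\pi_*M\in D(\Lambda)$ to be the degree zero part of $\check M$. For a grading shift of $\Rbar$, this computes the cohomology of a finite sum of line bundles on $\operatorname{Proj}P=\mathbf P^{d-1}$. Hence $\pi_*$ maps $\cX$ into $\cC$.

We next claim that
\begin{equation}\label{eq:torsion}
R_I[1/t]\otimes_\Lambda N=0\qquad\text{for }N\in\cC\text{ and }I\neq\emptyset.
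\end{equation}
Consider the quotient $k[\Delta][t]$ of $R$ by the ideal generated by the elements of positive degree. It is $t$-torsion-free and complete in each degree. Its reduction $k[\Delta]$ has a finite free resolution over $\Rbar$, induced from the Koszul resolution over $P$. Lifting generators one step at a time gives a finite free resolution of $k[\Delta][t]$ over $R$. Thus $R_I\otimes_Rk[\Delta][t]$ is perfect over $R_I$, and so is derived $t$-complete. It vanishes modulo $t$, so it is zero. Inverting $t$ proves \eqref{eq:torsion} for $N=k[\Delta]$. Resolving $k$ by free $k[\Delta]$-modules proves it for $N=k$, and hence for all $N\in\cC$.

Define $\pi^*N$ to be the image of $\fib(R\otimes_\Lambda N\to R[1/t]\otimes_\Lambda N)$ in the quotient category. By \eqref{eq:torsion}, we have $(\pi^*N)_I=R_I\otimes_\Lambda N$ for $I\neq\emptyset$. This is perfect over $R_I$, since $N$ is perfect over $\Lambda$. By \eqref{eq:maps}, $\pi^*N$ is compact, so it lies in $\cX$. Moreover
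\[
\pi_*\pi^*N=\Bigl(\lim_{I\neq\emptyset}(R_I)_0\Bigr)\otimes_\Lambda N.
\]
The map $\Lambda/\fa^n\to\lim_{I\neq\emptyset}(R_I/t^n)_0$ has a finite filtration whose graded pieces are sums of copies of the equivalences
\[
P_j\to R\Gamma(\mathbf P^{d-1},\mathcal O(j)),\qquad 0\leq j<n.
\]
Passing to the limit over $n$ gives $\Lambda\simeq\lim_{I\neq\emptyset}(R_I)_0$. Thus $\pi_*\pi^*$ is the identity.
\end{proof}

Lemmas~\ref{lem:X} and \ref{lem:retract} show that $\cN(\Perf A)=0$. In other words:

\begin{prop}\label{prop:KTC}
The trace $K(A[\eps],(\eps))\to\TC(A[\eps],(\eps))$ is an equivalence.
\end{prop}

\section{Realizing Cohomology Classes}\label{sec:TC}

For a discrete group ring, the contribution of the identity conjugacy class splits off from Hochschild homology. This is used in the study of assembly maps \cite{BHM,LRRV}. The identity of $H$ is not isolated, so we will work with shrinking neighborhoods of it, chosen compatibly with Frobenius.

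\subsection{Spherical Cochains}
We first lift $A$ to the sphere spectrum. The use of spherical cochains to control Frobenius follows \cite{Yua}.

\begin{lem}\label{lem:spherical}
There is a lax symmetric monoidal functor $C$ from connective spectra to spectra, with compatible lax symmetric monoidal transformations $E^{BQ}\to C(E)$, such that $\bA=C(\bS)$ has the following properties.
\begin{enumerate}
\item We have $C(k)=A$. The map $\bA\otimes E\to C(E)$ is an equivalence when $E$ has finitely generated homotopy groups.
\item For the trivial action, $\can:\bA\to\bA^{tC_p}$ is an equivalence. Write the Tate-valued Frobenius of $\bA$ as $\can\circ F$. Then $F\otimes k$ is homotopic to the identity of the $E_\infty$-$k$-algebra $A$.
\end{enumerate}
\end{lem}

\begin{proof}
For a finite $H$-set $Z$, define
\[
C(Z,E)=\Bigl(\lim_m\colim_Q(\tau_{\leq m}E)^{Z_{hQ}}\Bigr)^\wedge_p,
\]
and put $C(E)=C(*,E)$. Discrete $H$-modules have no cohomology above degree $d+1$. It follows that $C(Z,-)$ preserves cofiber sequences and lowers connectivity by at most $d+1$. The map $C(Z,\bS)\otimes E\to C(Z,E)$ is therefore an equivalence for finite $E$. By approximation with finite skeleta, it is one whenever $E$ has finitely generated homotopy groups. This proves (1).

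The spectrum $C(Z,\bS)$ is bounded below and $p$-complete, and has finite total mod $p$ homology. So it lies in the thick subcategory generated by $\bS^\wedge_p$. The Segal conjecture for $C_p$, which says that $\bS^{tC_p}\simeq\bS^\wedge_p$, shows that $\can$ is an equivalence for $C(Z,\bS)$. We obtain endomorphisms $F$ natural in $Z$. Thus $F\otimes k$ is an endomorphism of $Z\mapsto C(Z,k)$. This is the constant sheaf $k$ on the site of finite $H$-sets. It is initial among sheaves of $E_\infty$-$k$-algebras, so $F\otimes k$ is the identity.
\end{proof}

\subsection{Idempotents and Frobenius}

\begin{fact}[{\cite[\S IV.2]{NS}}]\label{fact:univ}
For an $E_\infty$-ring $B$, the ring $\THH(B)$ is the free $E_\infty$-ring with $\TT$-action on $B$. Its Frobenius $\varphi$ is the equivariant extension of the composite of the Tate diagonal $B\to(B^{\otimes p})^{tC_p}$ with the map to $\THH(B)^{tC_p}$.
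\end{fact}

Put
\[
T=\THH(A)=\THH(\bA)\otimes\THH(k),\qquad\Tbar=\THH(\bA)\otimes k,\qquad T^0=\bA\otimes\THH(k).
\]
Give $\bA$ the trivial $\TT$-action and the Frobenius $\can\circ F$. By Fact~\ref{fact:univ}, the collapse map $\THH(\bA)\to\bA$ is cyclotomic. So it gives a map of cyclotomic $E_\infty$-rings $q:T\to T^0$.

The ring $\Tbar$ is the Hochschild homology of $A$ over $k$. Since each $Q$ is a $p$-group, the Eilenberg--Moore theorem \cite{Dwy} gives $\Tbar\simeq\colim_Qk^{LBQ}$, where $LBQ$ is the free loop space. That space is the homotopy quotient of $Q$ by conjugation. Consequently
\begin{equation}\label{eq:HH}
\pi_{-i}\Tbar=H^i(H,C^\infty(H,k)),\qquad\pi_*T=\pi_*\Tbar\otimes_kk[u],
\end{equation}
where $H$ acts on locally constant functions by conjugation. In particular, $T$ is $(-d)$-connective.

A clopen conjugation-invariant subset $S\subset H$ thus gives an idempotent $e_S$ in $\pi_0\Tbar$ and in $\pi_0T$. Under \eqref{eq:HH}, the map $q$ is induced by evaluating functions at $1$. Hence
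\begin{equation}\label{eq:stalk}
T^0\simeq\colim_{S\ni1}T[e_S^{-1}].
\end{equation}
The idempotents in $\pi_0$ of an $E_\infty$-ring $B$ form the discrete space of $E_\infty$-maps $\bS\times\bS\to B$. As $\TT$ is connected, $e_S$ lifts uniquely to an idempotent of $\pi_0T^{h\TT}$. Write $\can(e_S)$ for the image of this lift in $\pi_0T^{tC_p}$.

\begin{lem}\label{lem:idem}
If $S'=\{g\in H:g^p\in S\}$, then $\varphi(e_{S'})=\can(e_S)$.
\end{lem}

\begin{proof}
The map $\TT\to\TT/C_p\simeq\TT$ induces endomorphisms $r$ of $\THH(\bA)$ and of $\Tbar$. They are $C_p$-equivariant for the trivial action on the target. On $LBQ$ the corresponding map traverses a loop $p$ times, so $r(e_S)=e_{S'}$. Consider
\[
\psi:T^{tC_p}\to\Tbar^{tC_p}\xrightarrow{r}(\Tbar_{\rm triv})^{tC_p}.
\]
We will show that $\psi$ kills no nonzero idempotent, so that it is injective on idempotents, and then compare images.

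The ring $T^{tC_p}$ is the limit of the rings $(\THH(\bA)\otimes\tau_{\leq m}\THH(k))^{tC_p}$, because $\Tbar$ is bounded below. It acts on the layers of this tower through $\Tbar^{tC_p}$. Inverting an idempotent commutes with limits. So an idempotent killed by the first arrow is zero.

For the second arrow, let $Y=LBQ$ and let $y$ generate $H^2(C_p,k)$. Traversing loops $p$ times is the natural map $Y^{hC_p}\to Y$. On homotopy groups, the second arrow is therefore the colimit over $Q$ of the restriction maps
\begin{equation}\label{eq:quillen}
H^*(Y_{hC_p},k)[1/y]\to H^*(BC_p\times Y^{hC_p},k)[1/y].
\end{equation}
Here we use that homotopy fixed points commute with filtered colimits of coconnective spectra. The space $Y_{hC_p}$ is a finite disjoint union of classifying spaces of finite groups. Let $D$ be an elementary abelian $p$-subgroup of one of them. If $D\to C_p$ is trivial, then $y$ restricts to zero on $D$. Otherwise $D=C_p\times D'$, and $BD\to Y_{hC_p}$ factors through $BC_p\times Y^{hC_p}$. So if $x\in H^*(Y_{hC_p},k)$ is killed by \eqref{eq:quillen}, then $yx$ restricts to zero on every $D$. By Quillen's theorem \cite{Qui}, $yx$ is nilpotent. Thus the kernel of the second arrow on $\pi_0$ consists of nilpotent elements.

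It remains to compute images. We have $\psi(\can e_S)=\can(e_{S'})$. On $\THH(\bA)$, Fact~\ref{fact:univ} gives $r^{tC_p}\circ\varphi\simeq\can\circ\THH(F)$, since both maps are equivariant and they agree on $\bA$. Let $k'=\tau_{\geq0}k^{tC_p}$, and let $\overline\varphi:\THH(k)\to k'$ be induced by Frobenius. Then $\psi\varphi$ and $\can:\Tbar\to(\Tbar_{\rm triv})^{tC_p}$ are the composites of
\[
\THH(F)\otimes\overline\varphi:T\to\THH(\bA)\otimes k'
\quad\text{and}\quad
1\otimes\can:\Tbar\to\THH(\bA)\otimes k'
\]
with one and the same map to $(\Tbar_{\rm triv})^{tC_p}$. The truncation $k'\to\pi_0k'=k$ induces $\THH(\bA)\otimes k'\to\Tbar$. This has nilpotent kernel on $\pi_0$, since $\pi_*\Tbar$ lies in degrees $[-d,0]$. Both images of $e_{S'}$ map to $e_{S'}$ under it, by Lemma~\ref{lem:spherical}(2). Hence they are equal, and $\psi\varphi(e_{S'})=\can(e_{S'})$.
\end{proof}

\subsection{Localizing at the Identity}
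We recall the weight decomposition for the dual numbers.

\begin{fact}[{\cite{HM,Spe}}]\label{fact:weights}
There are $\TT$-spectra $Y_n$ for $n\geq1$, with equivariant maps $Y_n\to Y_{pn}^{tC_p}$, such that for a $k$-algebra spectrum $B$ we have a natural cyclotomic equivalence
\[
\THH(B[\eps],(\eps))\simeq\bigoplus_{n\geq1}\THH(B)\otimes Y_n.
\]
The spectrum $Y_n$ is $(n-1)$-connective, and $Y_1=\Sigma^\infty\TT_+$.
\end{fact}

By a \emph{system of length $N$} we mean $\TT$-spectra $X_1,\dots,X_N$, whose underlying spectra are bounded below $k$-modules, with equivariant maps $X_n\to X_{pn}^{tC_p}$ for $pn\leq N$. Define
\[
\Phi_N(X_\bullet)=\fib\Bigl(\can-\varphi:\prod_{n\leq N}(X_n\otimes Y_n)^{h\TT}\to\prod_{n\leq N}\bigl((X_n\otimes Y_n)^{tC_p}\bigr)^{h\TT}\Bigr),
\]
where $\varphi$ sends weight $n$ to weight $pn$, and is zero when $pn>N$. Since $\varphi$ raises weights, $\Phi_N(X_\bullet)$ has a natural finite filtration with graded pieces
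\begin{equation}\label{eq:layers}
\Sigma(X_n\otimes Y_n)_{h\TT},\qquad1\leq n\leq N;
\end{equation}
see \cite[Lemma II.4.2]{NS}. In particular $\Phi_1(X_\bullet)=\Sigma X_1$. Each of $T$, $T^0$ and $\THH(k)$ gives a constant system of every length, and we put $\Phi=\lim_N\Phi_N$. By Fact~\ref{fact:weights} and the formula for $\TC$ in \cite{NS},
\[
\Phi(T)=\TC(A[\eps],(\eps)),\qquad\Phi(\THH(k))=\TC(k[\eps],(\eps))=K(k[\eps],(\eps)).
\]
The trace followed by $\Phi\to\Phi_1$ is the map $\tau$.

\begin{lem}\label{lem:cutoff}
The map $q:\Phi_N(T)\to\Phi_N(T^0)$ is surjective on homotopy groups.
\end{lem}

\begin{proof}
Choose $a$ with $p^a\geq N$. For an open normal subgroup $H'\subset H$ and $n\leq N$, put
\[
S_n=\{g\in H:g^{p^{a-v_p(n)}}\in H'\},\qquad e_n=e_{S_n}.
\]
Lemma~\ref{lem:idem} gives $\varphi(e_n)=\can(e_{pn})$ for $pn\leq N$. By the universal property of localization, the constant system $T$ is the product of the systems $(T[e_n^{-1}])_n$ and $(T[(1-e_n)^{-1}])_n$. Hence
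\[
\Phi_N(T)\to\Phi_N\bigl((T[e_n^{-1}])_n\bigr)
\]
has a section. As $H$ is torsion-free, the intersection of the sets $S_n$ over all $H'$ is $\{1\}$. By compactness, they form a basis of neighborhoods of $1$. So by \eqref{eq:stalk}, the colimit over $H'$ of the localized systems is the constant system $T^0$. By \eqref{eq:layers}, $\Phi_N$ commutes with this filtered colimit. The lemma follows.
\end{proof}

\begin{lem}\label{lem:section}
The map $\lambda\tau:K(k[\eps],(\eps))\to\Sigma^3k$ has a section.
\end{lem}

\begin{proof}
The spectrum $E=\Phi(\THH(k))$ has a direct factor $E'$ formed by the weights which are powers of $p$. By \eqref{eq:layers}, the fiber of $E'\to\Sigma\THH(k)$ is $p$-connective. As $p\geq5$, we get $\pi_3E'\simeq\THH_2(k)=k$. So some element of order $p$ in $\pi_3E$ maps to $1$ under $\lambda\tau$. Now $E$ is a $p$-complete module over $K(k)$, and $K(k)^\wedge_p=\ZZ_p$ by Quillen's computation. Our element therefore extends to a $\ZZ_p$-linear map $\Sigma^3k\to E$. Its composite with $\lambda\tau$ is an equivalence.
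\end{proof}

\begin{thm}\label{thm:realize}
Let $p\geq5$ and let $H$ be a torsion-free $p$-adic analytic pro-$p$ group. Every class in $H^3(H,k)$ equals $\theta(V)$ for some representation $V$ of $H$ over $k[\eps]$.
\end{thm}

\begin{proof}
We may assume $d\geq3$. We first show that the composite
\begin{equation}\label{eq:composite}
K_0(A[\eps])\xrightarrow{\tau}\pi_0\Sigma T\xrightarrow{q}\pi_0\Sigma T^0\xrightarrow{1\otimes\lambda}\pi_0\Sigma^3A=H^3(H,k)
\end{equation}
is surjective. Take $N\geq d$. By \eqref{eq:layers}, the fiber of $\Phi(T)\to\Phi_N(T)$ is connective. Proposition~\ref{prop:KTC} and Lemma~\ref{lem:cutoff} then show that $K_0(A[\eps],(\eps))$ surjects onto $\pi_0\Phi_N(T^0)$.

Let $\bA^{\rm triv}$ denote $\bA$ with Frobenius $\can$. The maps $F^{v_p(n)}\otimes1$ in weight $n$ define a map of systems $\bA^{\rm triv}\otimes\THH(k)\to T^0$ which is the identity in weight one. So we get a map
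\[
\bA\otimes\Phi(\THH(k))\to\Phi_N(T^0)
\]
whose composite to $\bA\otimes\Sigma^3k$ is $1\otimes\lambda\tau$. That composite has a section by Lemma~\ref{lem:section}. Hence \eqref{eq:composite} is surjective.

We now identify its values. Any $x\in K_0(A[\eps])$ comes from $K_0(k^{BQ}[\eps])$ for some $Q$. By additivity, suppose that it is the class of a perfect module $M$. Evaluation at the points of $BQ$ gives a commutative square
\[
\begin{array}{ccc}
K(k^{BQ}[\eps])&\xrightarrow{\ \tau\ }&\Sigma\THH(k^{BQ})\\
\downarrow&&\downarrow\\
K(k[\eps])^{BQ}&\xrightarrow{\ \tau\ }&\Sigma\THH(k)^{BQ}.
\end{array}
\]
The two maps from $\THH(k^{BQ})$ to $T^0=C(\THH(k))$, one through $T$ and one through $\THH(k)^{BQ}$, are equivariant $E_\infty$-maps which agree on $k^{BQ}$. They are homotopic by Fact~\ref{fact:univ}. Thus we may compute the image of $x$ along the bottom row, apply $\lambda$, and inflate from $Q$ to $H$.

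The left arrow sends $[M]$ to the class of the local system of fibers of $M$. This is a complex of $k[\eps][Q]$-modules which is perfect over $k[\eps]$. Truncating a free resolution, we can represent it by a bounded complex $V_\bullet$ of representations of $Q$ over $k[\eps]$. By additivity, the image of $x$ under \eqref{eq:composite} is $\sum_i(-1)^i\theta(V_i)$. Since $-\theta(V)=\theta(V^{\oplus(p-1)})$, this is the class of a single representation.
\end{proof}

Combining the theorem with Lemma~\ref{lem:theta} gives the statement we will use.

\begin{cor}\label{cor:vanish}
Let $p\geq5$, let $G$ be $p$-liftable, and let $H$ be a torsion-free analytic pro-$p$ group. Every continuous homomorphism $G\to H$ induces zero on $H^3(-,k)$.
\end{cor}

\section{Cohomological Dimension: Analytic Case}\label{sec:analytic}

From now on $p$ is any prime unless we say otherwise.

\subsection{Cup Products}
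At the two smallest primes we use De Clercq's examples.

\begin{fact}[{\cite[Theorems 6.1 and 7.1]{DeC}}]\label{fact:DC}
There are four commuting nilpotent matrices over $\FF_2$ with no commuting lifts to $\ZZ/4$. There are three commuting nilpotent matrices over $\FF_3$ with no commuting lifts to $\ZZ/9$.
\end{fact}

\begin{prop}\label{prop:cup}
Put $r=\delta_p+1$. There is an integer $m\geq2$, depending only on $p$, with the following property. If $G$ is $p$-liftable and $\chi_1,\dots,\chi_r\in H^1(G,k)$ lift to $H^1(G,\ZZ/p^m)$, then $\chi_1\cup\dots\cup\chi_r=0$.
\end{prop}

\begin{proof}
There is a representation $V$ of $\ZZ_p^r$ with $\xi_V\neq0$. This follows from Corollary~\ref{cor:vanish} if $p\geq5$, and from Fact~\ref{fact:DC} otherwise. Let $x_1,\dots,x_r$ be the coordinate characters modulo $p$. By Poincar\'e duality, there is $\alpha\in H^{r-2}(\ZZ_p^r,\End V)$ with
\[
\tr(\xi_V\cup\alpha)=x_1\cup\dots\cup x_r.
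\]
For large $m$, both $V$ and $\alpha$ come from $(\ZZ/p^m)^r$, and the equality holds in the cohomology of that group. Pull it back along the homomorphism $G\to(\ZZ/p^m)^r$ given by lifts of the $\chi_i$. The pullback of $\xi_V$ is zero.
\end{proof}

\subsection{Lifting in Low Dimensions}
In dimension two we lift a unipotent generator without changing its Jordan type. This is the minimally ramified lift of \cite[\S2.4.4]{CHT}; we argue with the centralizer as in \cite[\S5.2]{Boo}.

\begin{lem}\label{lem:two}
For odd $p$, a torsion-free analytic pro-$p$ group of dimension at most two is Witt-liftable.
\end{lem}

\begin{proof}
In dimension at most one the group is free. In dimension two it is a Demushkin group of Euler characteristic zero. So it has a presentation $\langle\sigma,\phi\mid\phi\sigma\phi^{-1}=\sigma^b\rangle$ with $b\in1+p\ZZ_p$.

Write a representation as $\bigoplus_ik[x]/x^{n_i}$ with $\sigma=1+x$, and lift $\sigma$ to $1+x$ on $\bigoplus_i\ZZ_p[x]/x^{n_i}$. The substitution $x\mapsto(1+x)^b-1$ is an automorphism $\phi_0$ which conjugates $\sigma$ to $\sigma^b$. Modulo $p$, the operator $\phi\phi_0^{-1}$ is $k[x]$-linear. Every $k[x]$-linear map $k[x]/x^{n_i}\to k[x]/x^{n_j}$ lifts to a $\ZZ_p[x]$-linear map. So $\phi\phi_0^{-1}$ lifts to an automorphism $s$ commuting with $\sigma$, and we lift $\phi$ to $s\phi_0$.
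\end{proof}

The extra dimension at $p=2$ comes from the following fact.

\begin{fact}[{\cite{DS,Mil}}]\label{fact:K2}
The Steinberg group of $\ZZ/4$ is a central extension of $\SL(\ZZ/4)$ by $K_2(\ZZ/4)\simeq\ZZ/2$. Lifts of $\operatorname{diag}(-1,-1,1)$ and $\operatorname{diag}(-1,1,-1)$ have nontrivial commutator $\{-1,-1\}$.
\end{fact}

\begin{lem}\label{lem:mod4}
Let $V$ be a representation over $\FF_2$ of a discrete or profinite group $G$. Then $\tr(\xi_V\cup\alpha)=0$ for every $\alpha\in H^1(G,\End V)$.
\end{lem}

\begin{proof}
Add trivial summands to $V$, and extend the cocycle $\alpha$ by $\tr\alpha$ on one of them and by zero on the rest. This does not change the class in question. So we may assume that $n=\dim V$ is odd and at least three, and that $\alpha$ takes values in $\fs=\mathfrak{sl}_n(\FF_2)$.

Pulling back $\SL_n(\ZZ/4)\to\SL_n(\FF_2)$ gives an extension $\Gamma$ of $G$ by $\fs$. Its class $\xi\in H^2(G,\fs)$ maps to $\xi_V$. Let $\widehat\Gamma\to\Gamma$ be the pullback of the Steinberg extension. Commutators in the Steinberg group define an $\SL_n(\FF_2)$-invariant bilinear form on $\fs$, which is nonzero by Fact~\ref{fact:K2}. Since $n$ is odd, $\fs$ is absolutely irreducible. The form is therefore $\tr(XY)$.

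The cocycle $\alpha$ defines an automorphism $\sigma(\gamma)=\alpha(g)\gamma$ of $\Gamma$, where $g$ is the image of $\gamma$ in $G$. Form the group of pairs in $\widehat\Gamma\times\widehat\Gamma$ lying over pairs $(\gamma,\sigma\gamma)$, and let $\Gamma'$ be its quotient by the diagonal $\ZZ/2$. The kernel $\fs'$ of $\Gamma'\to G$ is identified with $\fs\oplus\FF_2$ by $(X,z)\mapsto(\widehat X,\widehat Xz)$, where $\widehat X$ is any lift of $X$. By the commutator formula, $G$ acts on it by
\[
g(X,z)=\bigl(gX,\ z+\tr(\alpha(g)\cdot gX)\bigr).
\]
So the connecting map $H^2(G,\fs)\to H^3(G,\FF_2)$ of $0\to\FF_2\to\fs'\to\fs\to0$ is the trace pairing with $\alpha$. It kills $\xi$, because the class of $\Gamma'$ in $H^2(G,\fs')$ lifts $\xi$.
\end{proof}

\begin{remark}
By Poincar\'e duality, Lemma~\ref{lem:mod4} shows that every representation over $\FF_2$ of the fundamental group of a closed $3$-manifold lifts modulo $4$. This includes the quaternion group $Q_8$, contrary to a claim in \cite[\S4]{KM}. The representation considered there is the restriction of scalars of a three-dimensional representation over $\FF_4$ on which an element of order four has a single Jordan block. Its trace zero endomorphisms are free over the center of $Q_8$, hence projective over $Q_8$. So that representation does lift.
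\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
Let $H$ have dimension $d$. Suppose $d>\delta_p$. Take $m$ as in Proposition~\ref{prop:cup} and $U$ as in Fact~\ref{fact:lazard}(2). Every class in $H^1(U,k)$ lifts to $\ZZ/p^m$, and some product of $\delta_p+1$ such classes is nonzero. Thus $U$ is not $p$-liftable, and neither is $H$.

Suppose $d\leq\delta_p$. For odd $p$, apply Lemma~\ref{lem:two}. For $p=2$, the group $H\times\ZZ_2^{3-d}$ satisfies Poincar\'e duality in dimension three. All of its obstruction classes vanish by Lemma~\ref{lem:mod4}. So it is $2$-liftable, and hence so is $H$.
\end{proof}

\section{Cohomological Dimension in General}\label{sec:general}

Recall that if $\Gamma$ is a Sylow $p$-subgroup of $G$, then $\cd_pG<r$ if and only if $H^r(\Gamma,k)=0$.

\subsection{Absolute Galois Groups}
For Galois groups, the norm residue theorem reduces us to cup products.

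\begin{fact}[Rost--Voevodsky \cite{Voe}]\label{fact:BK}
If a field $L$ contains a primitive $p$-th root of unity, then $H^*(L,k)$ is generated in degree one.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
Fields of characteristic $p$ have $\cd_p\leq1$, so assume that $p$ is invertible in $K$. Take $m$ as in Proposition~\ref{prop:cup}, and put $K'=K(\sqrt{-1},\mu_{p^m})$. The Galois group of $K(\sqrt{-1})$ is torsion-free. So $\cd_pK'=\cd_pK(\sqrt{-1})$ by Serre's theorem \cite{Ser}.

Let $L$ be the fixed field of a Sylow $p$-subgroup of the Galois group of $K'$. That subgroup is $p$-liftable by Lemma~\ref{lem:basic}. By Kummer theory, $H^1(L,\ZZ/p^m)\to H^1(L,k)$ is surjective. Proposition~\ref{prop:cup} and Fact~\ref{fact:BK} give $H^{\delta_p+1}(L,k)=0$.
\end{proof}

\subsection{Arbitrary Profinite Groups}
In general, cohomology is not generated in degree one. We use Corollary~\ref{cor:vanish} instead, and the lifts to Witt vectors supply the analytic groups.

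\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma$ be a Sylow $p$-subgroup of $G$, and let $c\in H^3(\Gamma,k)$. Choose a finite quotient $\overline G$ of $G$ such that $c$ is inflated from the image $\overline\Gamma$ of $\Gamma$. Consider the faithful representation
\[
V=k[\overline G]\oplus\bigoplus_{D}\Ind_D^{\overline G}J_2
\]
of $\overline G$, where $D$ runs over the subgroups of order $p$. By hypothesis, it has a lift $\rho:G\to\GL_n(W(\FF))$. The group $H=\rho(\Gamma)$ is an analytic pro-$p$ group, and reduction modulo $p$ maps it onto $\overline\Gamma$. In particular, $c$ is pulled back from $H^3(H,k)$.

We claim that $H$ is torsion-free. Otherwise it has a subgroup of order $p$. The kernel of $\GL_n(W(\FF))\to\GL_n(\FF)$ is torsion-free, so this subgroup maps isomorphically onto one of the groups $D$. Then $V|_D$ lifts modulo $p^2$, and so does its direct summand $J_2$. This contradicts Lemma~\ref{lem:basic}.

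The group $\Gamma$ is $p$-liftable by Lemma~\ref{lem:basic}. Corollary~\ref{cor:vanish}, applied to $\Gamma\to H$, gives $c=0$. Hence $H^3(\Gamma,k)=0$ and $\cd_pG\leq2$.
\end{proof}

\end{document}
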